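\documentclass[11pt]{amsart}
\usepackage[a4paper,hmargin=3cm,vmargin=3.3cm]{geometry}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{problem}[theorem]{Problem}
\numberwithin{equation}{section}
\newcommand\R{\mathbb R}
\newcommand\Hy{\mathbb H}
\newcommand\Q{\mathcal Q}
\newcommand\x{\mathbf x}
\newcommand\n{\mathbf n}

\begin{document}

\begin{center}
{\bf\LARGE Curvature of stable minimal surfaces\\[2mm] in hyperbolic three-manifolds}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\vspace*{0.6cm}

\begin{quote}
{\small
\noindent{\bf Abstract}\hspace*{0.1cm}
We find the best constant in the curvature estimate for complete two-sided stable minimal surfaces in hyperbolic three-manifolds. Their principal curvatures never exceed the parameter $\lambda_*\approx3.11$ at which the hyperbolic Enneper surfaces lose stability. Equality occurs only at the centre of the critical Enneper surface. The constant remains best possible for closed embedded incompressible surfaces in closed hyperbolic three-manifolds. The proof compares geodesic disks about a point of maximal curvature with Enneper disks of the same area.

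\medskip
\noindent{\bf Keywords}\hspace*{0.1cm} stable minimal surface, hyperbolic three-manifold, curvature estimate

\smallskip
\noindent{\bf MSC (2020):}\hspace*{0.1cm} 53A10, 53C42, 57K32}
\end{quote}

\section{Introduction}

Let $S$ be a connected two-sided minimal surface immersed in a three-manifold of constant curvature $-1$. Denote its principal curvatures by $\pm\kappa$, where $\kappa\ge0$. We determine how large $\kappa$ can be when $S$ is complete and stable.

In a conformal coordinate $\zeta$ the fundamental forms of $S$ are $g=e^{2U}|d\zeta|^2$ and $\Re(Q\,d\zeta^2)$. The Codazzi equation says that $Q$ is holomorphic. We have $\kappa=|Q|e^{-2U}$, and the Gaussian curvature is $\mathcal K=-1-\kappa^2$, that is,
\begin{equation}\label{gauss}
\Delta U=e^{2U}+|Q|^2e^{-2U}.
\end{equation}
Conversely, such data on a simply connected surface determine a minimal immersion into $\Hy^3$, uniquely up to congruence.

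The surface is \emph{stable} if
\begin{equation}\label{stab}
\int_S\bigl(|\nabla f|^2+2(1-\kappa^2)f^2\bigr)\,dA\ge0
\end{equation}
for all compactly supported $f$. Equivalently, some $h>0$ satisfies $\Delta_gh\le2(1-\kappa^2)h$; see \cite{FCS}, and take the first eigenfunction if $S$ is closed. In particular, stability passes to coverings.

\subsection{Hyperbolic Enneper surfaces}
For $\lambda\ge0$ put $Q\equiv\lambda$. Let $U$ be the radial solution of \eqref{gauss} with $U(0)=0$, on its maximal disk $|\zeta|<R$. We denote the resulting surface by $E_\lambda$ and call $\zeta=0$ its \emph{centre}. The same recipe in $\R^3$ produces Enneper's surface. Surfaces with this intrinsic rotational symmetry go back to Smyth \cite{Smyth}; see \cite{DIK} for hyperbolic space.

As $U$ increases, $\kappa$ decreases from the value $\lambda$ at the centre. Let $r$ be the distance from the centre and $\ell=|\zeta|e^U$. Then $\ell_{rr}=(1+\kappa^2)\ell$. If $r$ were bounded, so would be $\ell$ and $\ell_r=1+|\zeta|U'$, and $U$ could be continued. Hence $E_\lambda$ is complete. From $\ell\ge\sinh r$ and $d\log|\zeta|=dr/\ell$ we get $R\le2$, so
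\begin{equation}\label{decay}
\kappa=\lambda|\zeta|^2\ell^{-2}\le4\lambda\sinh^{-2}r.
\end{equation}
We define
\[
\lambda_*=\sup\{\lambda:\ E_\lambda\text{ is stable}\}.
\]

\section{The Heinz--Schoen problem in hyperbolic space}

\begin{problem}\label{prob}
What is the least upper bound of $\kappa$ over all complete two-sided stable minimal surfaces in hyperbolic three-manifolds? What is it for closed surfaces in closed manifolds?
\end{problem}

The prototype of this question is due to Heinz \cite{Heinz}, who bounded the curvature at the centre of a Euclidean minimal graph over the unit disk. Finn and Osserman \cite{FO} obtained the best constant $\pi^2/2$ for a horizontal tangent plane, by comparison with Scherk's surface. Kalaj \cite{Kalaj}, whose paper is our starting point, reduced the general case to a family of Scherk type surfaces. That programme was completed by Kalaj and Melentijevi\'c \cite{KM}, and for Hopf's weighted estimate by Kalaj and Zhu \cite{KZ}.

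Schoen \cite{Schoen} showed that stability alone gives a curvature estimate, in any three-manifold; see also \cite{RST}. We use the following case of his theorem: \emph{there is an absolute constant that bounds $\kappa$ on every complete two-sided stable minimal surface immersed in $\Hy^3$.} In particular, $\lambda_*<\infty$.

In $\R^3$ the corresponding surfaces are planes. In hyperbolic geometry they are abundant, since every incompressible two-sided closed surface in a closed hyperbolic three-manifold is homotopic to one. This makes Schoen's constant a standard tool in three-dimensional topology; \cite{LT} is a recent example. By \eqref{stab}, surfaces with $\kappa\le1$ are stable, and this range was studied by Uhlenbeck \cite{Uhl}. Helicoids stay stable until $\max\kappa$ reaches about $2.18$ \cite{Wang}. To our knowledge, neither the best constant nor an extremal surface has been identified.

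\section{The main results}

\begin{theorem}\label{main}
Let $S$ be a complete two-sided stable minimal surface immersed in a hyperbolic three-manifold. Then at every point
\[
\kappa\le\lambda_*,\qquad\text{that is,}\qquad \mathcal K\ge-1-\lambda_*^2 .
\]
The surface $E_{\lambda_*}$ is stable. Equality holds at $p$ if and only if the universal cover of $S$ is congruent to $E_{\lambda_*}$, with its centre lying over $p$.
\end{theorem}

The inequality is strict on closed surfaces, because $\kappa$ tends to zero at infinity on $E_{\lambda_*}$. Even so, the constant cannot be lowered for them.

\begin{theorem}\label{closed}
For every $\varepsilon>0$ there is a closed hyperbolic three-manifold containing a closed, embedded, two-sided, incompressible, stable minimal surface with $\max\kappa>\lambda_*-\varepsilon$.
\end{theorem}

Thus both parts of Problem~\ref{prob} have the answer $\lambda_*$. The bound applies to least area surfaces and to complete graphs along a Killing field, but we do not claim that it is sharp in these smaller classes.

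\begin{remark}
The number $\lambda_*$ is the largest $\lambda$ for which the solution of the ordinary differential equation \eqref{jacobi} stays positive. To evaluate it, one can locate the turning point of $y=\lambda R^2/4$ as a function of $\lambda$. Solving \eqref{gauss} by a quotient of two power series, one finds $y$ as the first positive zero of the denominator
\[
1-\frac y\lambda-\frac{y^2}2-\frac{2\lambda-\lambda^{-1}}{18}\,y^3+\frac{y^4}{24}+\frac{4\lambda-11\lambda^{-1}}{1800}\,y^5+\cdots .
\]
This gives $\lambda_*\approx3.11$ and $1+\lambda_*^2\approx10.7$. These decimals are numerical approximations, and no proof below uses them.
\end{remark}

\begin{corollary}\label{cmc}
Let $S$ be a complete two-sided surface of constant mean curvature $H\in(-1,1)$ in a hyperbolic three-manifold, with nonnegative Jacobi form on all compactly supported functions. Then its principal curvatures satisfy the sharp inequality $|\kappa_i-H|\le\lambda_*\sqrt{1-H^2}$.
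\end{corollary}

\section{Proof of main results}

As in \cite{FO,Kalaj}, we compare with a family of model surfaces. Here the comparison is intrinsic. We test \eqref{stab} with functions that are constant on geodesic circles, an idea of Pogorelov \cite{Pog} (see also \cite{CM}). We transplant the radial Jacobi field of $E_\lambda$ according to enclosed area. Theorem~\ref{main} then reduces to an averaged comparison of total curvatures, which we obtain from the isoperimetric inequality for the flat metric $|Q||d\zeta|^2$.

\subsection{Geodesic disks}
Let $S$ be a complete simply connected minimal surface in $\Hy^3$, and let $p\in S$. Since $\mathcal K<0$, the geodesic disks $B$ about $p$ are smooth. Put
\[
a=\frac{\operatorname{Area}B}{2\pi},\qquad b=\frac1{2\pi}\int_B\kappa^2\,dA,\qquad \theta=a+b,\qquad X=\Bigl(\frac{\operatorname{Length}\partial B}{2\pi}\Bigr)^2 .
\]
A prime denotes $d/da$, and $\langle\cdot\rangle$ is the mean over $\partial B$ with respect to arclength. The coarea and Gauss--Bonnet formulas give
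\[
b'=\langle\kappa^2\rangle,\qquad X'=2(1+\theta).
\]
For $f=f(a)$ the left side of \eqref{stab} is $2\pi\Q_S(f)$, where
\[
\Q_S(f)=\int_0^\infty\bigl(Xf'^2+2(1-b')f^2\bigr)\,da .
\]
If $\kappa\le\lambda$ and $t=(1+\lambda^2)a$, then
\begin{equation}\label{rough}
\theta\le t,\qquad a(2+a)\le X\le a(2+t),\qquad \frac\theta X\le\frac{1+\lambda^2}{2+t}\quad\text{for }t\le2 .
\end{equation}
For the last inequality, $\theta'\le1+\lambda^2$ gives $(1+\lambda^2)X\ge2t+\theta^2$, and $2t+\theta^2-\theta(2+t)=(t-\theta)(2-\theta)\ge0$.

\subsection{The surfaces $E_\lambda$ and auxiliary results}\label{model}
Let $\lambda>0$. We write $b_\circ,\theta_\circ,X_\circ$ for the above functions on $E_\lambda$, taken about the centre. Let $k(a)$ be the value of $\kappa^2$ on $E_\lambda$, and put $Y=kX_\circ$. Integrating $\Delta_g\log k=-4(1+k)$ over $B$ gives
\[
b_\circ'=k,\qquad X_\circ'=2(1+\theta_\circ),\qquad X_\circ k'=-4\theta_\circ k,\qquad k(0)=\lambda^2 .
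\]
We shall also use $s=b_\circ(a)$ as a variable. Differentiation verifies that
\begin{equation}\label{ident}
Y=s(2-s)-2\int_0^sa\,ds,\qquad X_\circ-Y=\theta_\circ^2-2(b_\circ-a),
\end{equation}
and
\begin{equation}\label{ins}
a_s=1/k,\qquad (\log k)_s=-4(a+s)/Y .
\end{equation}
The radial Jacobi field $\phi$ is the regular solution of
\begin{equation}\label{jacobi}
(X_\circ\phi')'=2(1-k)\phi,\qquad\phi(0)=1 .
\end{equation}
Let $a_*$ be its first zero, with $a_*=\infty$ if there is none. Then $E_\lambda$ is stable exactly when $a_*=\infty$.

\begin{lemma}\label{aux}
\begin{enumerate}
\item[(i)] If $\beta>0$ is a value of $b_\circ$, then $Y\ge2s(1-s/\beta)$ for $0\le s\le\beta$.
\item[(ii)] $b_\circ<6/5$ on $[0,a_*)$.
\item[(iii)] For fixed $a>0$, the number $b_\circ(a)$ is strictly increasing in $\lambda$.
\item[(iv)] $\lambda_*\ge\sqrt3$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Since $k$ decreases, $a/s$ increases. By \eqref{ident}, so does $(2s-Y)/s^2$. At $s=\beta$ this quotient is less than $2/\beta$.

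(ii) Suppose that $b_\circ$ takes the value $\beta=6/5$ before $a_*$, and let $f=(\beta-s)_+$. As $\phi>0$ on the support of $f$, we have $\Q_{E_\lambda}(f)\ge0$. From \eqref{ident} and $Y(\beta)>0$,
\[
\Q_{E_\lambda}(f)=\beta^2(1-\beta)+\int f^2\,da,\qquad 2\int f\,da<\beta(2-\beta).
\]
By \eqref{ident} and \eqref{ins}, $(\log k)_s\le-4/(2-s)$. So $da$ is an increasing multiple of $(2-s)^{-4}ds$. For the latter measure on $[0,6/5]$, the integrals of $f^2$ and $f$ are $9/100$ and $27/160$. Hence $f(f-8/15)$ has integral zero for that measure. It changes sign once, from positive to negative, so its integral for $da$ is nonpositive. Thus
\[
\Q_{E_\lambda}(f)<-\frac{36}{125}+\frac8{15}\cdot\frac{12}{25}=-\frac4{125},
\]
a contradiction.

(iii) Compare two parameters at equal values of $s$. While $k$ is larger for the larger parameter, $a$ is smaller and $Y$ is larger. By \eqref{ins} the ratio of the two functions $k$ then increases, so these inequalities persist. Inverting $a(s)$ gives the claim.

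(iv) Let $\lambda^2\le3$ and $h=k^{1/4}$. By \eqref{ident},
\[
\frac{(X_\circ h')'}h-2(1-k)=\frac{\theta_\circ^2}{X_\circ}+k-3=\frac{2(b_\circ-a)}{X_\circ}-2\le0,
\]
since $b_\circ-a\le2a\le X_\circ$. So $E_\lambda$ is stable.
\end{proof}

Call $\lambda$ \emph{subcritical} if there is $a_1<a_*$ with $k(a_1)<1$ and $\phi'(a_1)>0$. This condition is open in $\lambda$. It implies that $\phi$ increases beyond $a_1$, and hence that $E_\lambda$ is stable.

\begin{lemma}\label{weight}
Suppose that $\lambda$ is not subcritical, and extend $\phi$ by zero beyond $a_*$. Put
\[
w=-4\phi\phi'-2\int_a^{a_*}\phi'^2\,da .
\]
Then $w>0$ and $(w/k)'<0$ on $(0,a_*)$. If $S$ is complete, simply connected and stable, then for every base point
\begin{equation}\label{test}
0\le\Q_S(\phi)=-\int_0^{a_*}w\,(b-b_\circ)\,da .
\end{equation}
\end{lemma}

\begin{proof}
First let $a_*=\infty$. Where $k<1$ we have $\phi'\le0$, so $-X_\circ\phi'$ is nonnegative and decreasing there. By \eqref{jacobi}, $\phi$ is integrable and eventually convex. Also $\phi'=O(a^{-2})$ and $\phi=O(a^{-1})$. Hence $w$ is defined, and convexity gives $w\ge-2\phi\phi'\ge0$ for large $a$. If instead $a_*<\infty$, then $w(a_*)=0$. In both cases $w>0$ will follow from $(w/k)'<0$.

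Put $z=-X_\circ\phi'/\phi$. Then $z'=z^2/X_\circ+2(k-1)$, so $z>2(b_\circ-a)$. By \eqref{jacobi},
\[
-X_\circ^2w'=2\phi^2\bigl(z^2+4(1+\theta_\circ)z+4(X_\circ-Y)\bigr).
\]
Using $X_\circ w\le4z\phi^2$ and then \eqref{ident}, we obtain
\begin{align*}
-kX_\circ^2(w/k)'=-X_\circ^2w'-4\theta_\circ X_\circ w
&\ge2\phi^2\bigl(z^2+4(1-\theta_\circ)z+4(X_\circ-Y)\bigr)\\
&=2\phi^2\bigl((z-2\theta_\circ)^2+4(z-2b_\circ+2a)\bigr)>0 .
\end{align*}

The curvature of $S$ is bounded by Schoen's theorem. So \eqref{rough} and the decay of $\phi$ show that $\phi(a)\in H^1(S)$, and it may be used in \eqref{stab}. Since $\Q_{E_\lambda}(\phi)=0$,
\[
\Q_S(\phi)=\int_0^{a_*}\bigl((X-X_\circ)\phi'^2-2(b-b_\circ)'\phi^2\bigr)\,da .
\]
Integrate both terms by parts, using $(X-X_\circ)'=2(b-b_\circ)$. The boundary terms vanish, and \eqref{test} follows.
\end{proof}

\begin{corollary}\label{crit}
A parameter $\lambda>0$ is subcritical if and only if $\lambda<\lambda_*$. The surface $E_\lambda$ is stable if and only if $\lambda\le\lambda_*$.
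\end{corollary}

\begin{proof}
If $\lambda$ is subcritical, then $\lambda<\lambda_*$ by openness. If it is not, \eqref{test} and Lemma~\ref{aux}(iii) show that no $E_\mu$ with $\mu>\lambda$ is stable, so $\lambda\ge\lambda_*$. Finally, \eqref{stab} passes to the limit $\lambda\uparrow\lambda_*$.
\end{proof}

\subsection{Comparison of total curvatures}
The next proposition is the core of the paper. It does not assume stability.

\begin{proposition}\label{comp}
Let $\lambda\ge\sqrt3$, and let $S$ be a complete simply connected minimal surface in $\Hy^3$ with $\kappa\le\kappa(p)=\lambda$. Regard $\delta=b-b_\circ$ as a function of $s=b_\circ(a)$. Then
\[
\int_0^\beta\delta\,ds\ge0
\]
for every value $\beta\le6/5$ of $b_\circ$. If $\delta$ vanishes near $s=0$, then $S$ is congruent to $E_\lambda$ with centre $p$.
\end{proposition}

\begin{proof}
\emph{Step 1. A differential inequality.} Put
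\[
\nu=\frac1{\pi X}\int_B\kappa\,dA,\qquad \epsilon=\langle\kappa^2\rangle-\nu^2 .
\]
A conformal metric on a disk whose density has subharmonic logarithm satisfies $4\pi\operatorname{Area}\le\operatorname{Length}^2$ (Carleman, Beckenbach and Rad\'o \cite{BR}). For the metric $\kappa g=|Q||d\zeta|^2$ this says
\begin{equation}\label{iso}
\sqrt\nu\le\langle\sqrt\kappa\rangle .
\end{equation}
In particular, $\nu\le\langle\kappa\rangle\le\lambda$ and $\epsilon\ge0$. With $d=\sqrt\kappa-\sqrt\nu$ we have
\[
\kappa-\nu=2\nu^{1/2}d+d^2,\qquad \kappa^2-\nu^2=4\nu^{3/2}d+(\kappa+2\sqrt{\kappa\nu}+3\nu)\,d^2 .
\]
Since $\langle d\rangle\ge0$ and $\kappa\le\lambda$, it follows that $\epsilon\le(\lambda+2\sqrt{\lambda\nu}+3\nu)(\langle\kappa\rangle-\nu)$. Also $X\nu'=2(\langle\kappa\rangle-\nu)-2\theta\nu$. Therefore
\begin{equation}\label{key}
X(\nu^2)'\ge c\,\epsilon-4\theta\nu^2,\qquad\text{where}\quad c=\frac4{\tau^2+2\tau+3},\quad\tau=\sqrt{\lambda/\nu}.
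\end{equation}
Set $\Phi=\nu^2/k-1$. Then
\begin{equation}\label{deltas}
\delta_s=\Phi+\epsilon/k .
\end{equation}

\emph{Step 2. We show that $\delta\ge0$ and $\Phi\ge0$ for $s\le1/4$.} Recall that $t=(1+\lambda^2)a$. For $t\le2$, \eqref{key} and \eqref{rough} give $\tau\le1+t/2$. Likewise $k\ge\lambda^2(1+t/2)^{-4}$. Integrating, and using $\lambda^2\ge3$, we get
\[
\theta_\circ\ge j(t),\qquad s\ge\tfrac34j(t),\qquad\text{where } j(t)=\tfrac23\bigl(1-(1+t/2)^{-3}\bigr).
\]
The function $j$ is concave and $j(21/40)>1/3$. So for $v=4s\le1$,
\[
\theta\le t\le\tfrac{21}{40}v,\qquad\theta_\circ\ge t/2 .
\]
As $X_\circ\le a(2+t)$, this gives $\bigl(ka(2+t)\bigr)'\le k(2+2t-4\theta_\circ)\le2k$. Hence $kX\le2s$.

Put
\[
q=\tfrac35(1-v^2),\qquad\rho=\frac{2-2\theta-q}{kX}.
\]
We have $\tau^2+2\tau+3\le6+1.2v$ and $q(6+1.2v)\le3.6+0.72v-3.6v^2<4$. Thus $c\ge q$. Moreover, $2-2\theta-q\ge1.4-1.05v+0.6v^2\ge0.94$, so $\rho\ge1.88/v$ and
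\begin{equation}\label{barrier}
v(\rho q-4-q_s)\ge3.672v^2-4v+1.128>0 .
\end{equation}

Let $D=X-X_\circ$. Since $kX\Phi=X(\nu^2-k)$, inequality \eqref{key} yields
\[
(kX\Phi)_s\ge c\,\epsilon/k+2(1-\theta)\Phi-4\delta+4\theta_\circ D/X_\circ .
\]
Let $P=kX\Phi-q\delta$. By \eqref{deltas} and $c\ge q$,
\[
P_s\ge\rho P+(\rho q-4-q_s)\delta+\frac{4\theta_\circ}{X_\circ}D,\qquad
\delta_s\ge\frac{P+q\delta}{kX},\qquad D_s=\frac{2\delta}k .
\]
All the coefficients are nonnegative, by \eqref{barrier}. Write $f_-=\max(-f,0)$ and let $N=P_-+\frac35\delta_-+D_-$. Since $kX=2s+O(s^2)$, we have $\rho+3/(5kX)=1/s+O(1)$. Consequently $N_s\le(1/s+C)N$ almost everywhere, for some constant $C$. So $e^{-Cs}N/s$ is nonincreasing.

Near $p$ we have $\kappa=\lambda+O(a)$, which gives $N=O(s^2)$. Hence $N\equiv0$. Thus $P,\delta\ge0$, and then $\Phi\ge0$.

\emph{Step 3. Larger disks.} Fix $0<\beta\le6/5$, and define $a_1$ by $b_\circ(a_1)=\beta/5$. Step 2 applies on $[0,a_1]$. The function $\hat X=X_\circ+2\int_0^a\delta_+\,da$ equals $X$ at $a_1$ and dominates both $X$ and $X_\circ$. Therefore
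\begin{align*}
\int_{a_1}^a\frac\theta X\,da=\frac12\log\frac{X(a)}{X(a_1)}-\int_{a_1}^a\frac{da}X
&\le\frac12\log\frac{\hat X(a)}{\hat X(a_1)}-\int_{a_1}^a\frac{da}{\hat X}\\
&=\int_{a_1}^a\frac{\theta_\circ+\delta_+}{\hat X}\,da\le\int_{a_1}^a\frac{\theta_\circ+\delta_+}{X_\circ}\,da .
\end{align*}
With \eqref{key}, \eqref{deltas} and $\Phi(a_1)\ge0$, this gives
\[
\delta_s\ge\Phi\ge\log\frac{\nu^2}k\ge-4\int_{\beta/5}^s\frac{\delta_+}Y\,ds .
\]
Pass to the variable $u=s/\beta\in[1/5,1]$. By Lemma~\ref{aux}(i),
\begin{equation}\label{volterra}
\delta_u\ge-M,\qquad M(u)=\int_{1/5}^uV\delta_+\,du,\qquad V(u)=\frac{12}{5u(1-u)} .
\end{equation}

We first check that $\delta\ge0$ up to $u_2=16/25$. Put $x=u-1/5$ and $\eta=1-\frac{15}2x^2+\frac{11}2x^3$. On $[1/5,u_2]$ the function $\eta$ decreases to $\eta(u_2)=0.016512>0$, and
\[
-u(1-u)(\eta_{uu}+V\eta)=\tfrac3{25}\,x\,(31-140x+165x^2)\ge0 .
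\]
So $m=-\eta_u/\eta$ is nonnegative, vanishes at $1/5$, and satisfies $m_u\ge m^2+V$. For $Z=m\delta-M$ we find
\[
Z_u\ge mZ-V\delta_-,\qquad\delta_u\ge Z-m\delta .
\]
The sum $Z_-+\delta_-$ vanishes at $1/5$. By Gronwall's inequality it vanishes on $[1/5,u_2]$.

If $\delta(u)<0$, let $u_0\ge u_2$ be the last zero of $\delta$ before $u$. Then $M$ is constant on $[u_0,u]$, so \eqref{volterra} gives
\[
\delta_-(u)\le(u-u_0)M(u_0)\le\int_{1/5}^u\bigl(u-\max(y,u_2)\bigr)V(y)\delta_+(y)\,dy .
\]
Integrating over $u\in[u_2,1]$, we obtain
\[
\int_0^1\delta_-\,du\le\int_{1/5}^1\tfrac12\bigl(1-\max(y,u_2)\bigr)^2V(y)\,\delta_+(y)\,dy .
\]
For $y\le u_2$ the coefficient of $\delta_+$ is at most $\frac12(\frac9{25})^2\cdot15=0.972$. For $y\ge u_2$ it is $6(1-y)/(5y)<1$. Hence $\int_0^1\delta\,du\ge0$.

\emph{Step 4. Equality.} Suppose that $\delta=0$ near $0$. By \eqref{deltas} and Step 2, $\Phi=\epsilon=0$ there. Then $\langle\kappa^2\rangle=\nu^2\le\langle\kappa\rangle^2$, so $\kappa^2=k(a)$ near $p$. The metric near $p$ is therefore rotationally symmetric, and it is that of $E_\lambda$ because $X=X_\circ$. In the coordinate $\zeta$ we have $|Q|=\lambda$, so $Q\equiv\lambda$ after a rotation. Both surfaces are analytic, complete and simply connected. Hence they are congruent.
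\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Pass to the universal cover of $S$, immersed in $\Hy^3$. By Schoen's theorem, $\lambda=\sup\kappa$ is finite. Assume that $\lambda\ge\lambda_*$.

Suppose first that $\kappa(p)=\lambda$ at some point $p$. By Lemma~\ref{aux}(ii),(iv) and Proposition~\ref{comp}, the function $I(T)=\int_0^T\delta k\,da$ is nonnegative on $[0,a_*)$. By Corollary~\ref{crit}, Lemma~\ref{weight} applies. Integration by parts gives
\[
0\ge\int_0^{a_*}w\delta\,da\ge-\int_0^{a_*}(w/k)'I\,da\ge0 .
\]
So $I\equiv0$, and $S$ is congruent to $E_\lambda$ with centre $p$. As $S$ is stable, $\lambda=\lambda_*$.

In general, choose $p_n$ with $\kappa(p_n)\to\lambda$, and move their images to a fixed point by isometries of $\Hy^3$. The second fundamental form is bounded, and by elliptic estimates so are its derivatives. A subsequence therefore converges smoothly, in normal coordinates at $p_n$, to a complete simply connected stable minimal surface. On the limit the maximum $\lambda$ is attained, so again $\lambda=\lambda_*$.

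The stability of $E_{\lambda_*}$ is part of Corollary~\ref{crit}.
\end{proof}

\subsection{The ideal boundary of $E_\lambda$}
For Theorem~\ref{closed} we need the following fact.

\begin{lemma}\label{emb}
For $0\le\lambda\le\lambda_*$, the map $E_\lambda\to\Hy^3$ is injective and is a quasi-isometric embedding.
\end{lemma}

\begin{proof}
We use the hyperboloid model, with coordinates $x_0,\dots,x_3$ and a dot for the Lorentz product. Write $\zeta=|\zeta|e^{i\omega}$. Let $\x$ be the position vector, $\n$ the normal, $e_1=\x_r$ and $e_2=\x_\omega/\ell$. Then
\begin{gather*}
(e_1)_r=\x+\kappa\cos2\omega\,\n,\qquad (e_2)_r=-\kappa\sin2\omega\,\n,\\
\n_r=\kappa(\sin2\omega\,e_2-\cos2\omega\,e_1),\qquad \n_\omega=\ell\kappa(\sin2\omega\,e_1+\cos2\omega\,e_2).
\end{gather*}
At the centre take $\x=\partial_0$, $e_1=\cos\omega\,\partial_1+\sin\omega\,\partial_2$ and $\n=\partial_3$. The symmetries $\omega\mapsto-\omega$ and $\omega\mapsto\pi-\omega$ reverse $x_2$ and $x_1$, respectively. The symmetry $\omega\mapsto\pi/2-\omega$ interchanges $x_1,x_2$ and reverses $x_3$.

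By \eqref{decay}, $\kappa e^r$ is integrable. The radial equations, written for $e^{-r}(\x\pm e_1)$, $e_2$ and $\n$, thus give
\begin{equation}\label{asym}
\x=e^r\xi+O(e^{-r}),\qquad e^{-r}e_1\to\xi,\qquad e_2\to T,\qquad\n\to N,
\end{equation}
uniformly in $\omega$ and $\lambda\le\lambda_*$. Similarly $e^{-r}\ell\to\ell_\infty>0$. The angular equations become
\begin{equation}\label{ang}
\xi_\omega=\ell_\infty T,\qquad N_\omega=\lambda R^2\ell_\infty^{-1}\sin2\omega\;\xi .
\end{equation}
Here $T,N$ are orthonormal and orthogonal to $\xi$. The curve $\xi$ lies in the closed future light cone and has spacelike derivative, so it never vanishes. It defines a regular closed curve $\gamma$ in $\partial\Hy^3$, depending continuously on $\lambda$ in $C^1$. For $\lambda>0$, integrating \eqref{ang} gives
\begin{equation}\label{nest}
N(\omega_1)\cdot\xi(\omega_2)>0\qquad(0\le\omega_1<\omega_2\le\pi/2).
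\end{equation}
This is the Tait--Kneser nesting of osculating circles. It shows that $\gamma$ is injective on $[0,\pi/2]$.

\emph{We claim that $\xi_1(0)>0$.} Along $\omega=0$ put $x=\x_1$ and $n=-\n_1$. Then $x_{rr}=x-\kappa n$ and $n_r=\kappa x_r$, with $x=n=0$ and $x_r=1$ at the centre. Writing $\theta=\theta_\circ$, we also have $\ell_r=1+\theta$ and $\ell\kappa_r=-2\theta\kappa$. Define $W=\ell_rx-\ell x_r$ and
\[
G=(\ell x_{rr})_r-2(1-k)\ell x_r=(k-1)\ell x_r+(1+\theta)x-(1-\theta)\kappa n .
\]
Differentiation gives
\[
W_r=\ell(kx+\kappa n),\qquad G_r+\frac{2\theta}\ell G=2W_r+\frac{2\theta}\ell W,\qquad
\bigl(\ell\phi^2(x_r/\phi)_r\bigr)_r=\phi G .
\]
As long as $x_r>0$ we have $x,n\ge0$, hence $W,G\ge0$, and hence $x_r\ge\phi$. Since $\phi>0$ by stability, this holds for all $r$. Then $n\le\lambda x$, so $(x+x_r)_r\ge(1-\lambda\kappa)(x+x_r)$. As $\kappa$ is integrable, the claim follows.

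\emph{Next, $\xi_1>0$ on $[0,\pi/2)$.} This holds for $\lambda=0$. It is an open condition, because symmetry gives $\xi_1(\pi/2)=0$ and $T(\pi/2)=-\partial_1$. At a first parameter where it fails, $\xi_1$ and $\xi_2$ are nonnegative on $[0,\pi/2]$, and $\xi_1=T_1=0$ at some interior point $\omega_1$. Then $N(\omega_1)=\pm\partial_1+\mu\,\xi(\omega_1)$ for some real $\mu$. Since $N_2(0)=0$, \eqref{ang} gives $N_2(\omega_1)>0$, so $\mu>0$. But then
\[
N(\omega_1)\cdot\xi(\pi/2)=\mu\,\xi(\omega_1)\cdot\xi(\pi/2)\le0,
\]
contrary to \eqref{nest}.

By symmetry, the four open quarters of $\gamma$ lie over the four open quadrants of the $(x_1,x_2)$-plane, and their endpoints lie over the four open half-axes. So $\gamma$ is a $C^1$ embedding, and in particular it is bi-Lipschitz.

Polar coordinates identify $E_\lambda$ with $\Hy^2$ in a bi-Lipschitz way, since $\ell\asymp\sinh r$. By \eqref{asym}, $\x(r,\omega)$ stays a bounded distance from the point at distance $r$ on the ray from the centre to $\gamma(\omega)$. The hyperbolic law of cosines now shows that $\x$ is a quasi-isometric embedding, uniformly in $\lambda\le\lambda_*$.

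Two distinct points with the same image are therefore joined by a geodesic of $E_\lambda$ whose length lies between two positive constants. This geodesic meets $\{\kappa\ge1\}$, because curves of curvature less than one in $\Hy^3$ are simple. So such pairs stay in a compact set away from the diagonal, and injectivity is open in $\lambda$. At a first non-injective parameter, two sheets would touch and would coincide by the maximum principle. Analytic continuation would give a nontrivial isometry of $E_\lambda$ that leaves $\x$ unchanged. It would fix the centre, the only maximum of $\kappa$, which is impossible for an immersion.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{closed}]
Fix a positive $\lambda\in(\lambda_*-\varepsilon,\lambda_*)$. It is subcritical, so let $a_1$ be as in that definition. For small $c>0$, the regular solution of $(X_\circ h')'=(2-2k-c)h$, $h(0)=1$, is positive on $[0,a_1]$ and has $h'(a_1)>0$. Multiply $h'$ by a cutoff that decreases to zero just after $a_1$, where $k<1$. We obtain a smooth $h>0$ on $E_\lambda$, constant outside a compact set, with
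\begin{equation}\label{super}
\inf\bigl(-\Delta_gh+2(1-k)h\bigr)>0 .
\end{equation}

Let $\sigma$ be the Poincar\'e metric of $|\zeta|<R$. Write $g=e^{2\psi}\sigma$ and $\alpha=\lambda\,d\zeta^2$. Then $|\alpha|_\sigma\le Ce^{-2d_\sigma(0,\cdot)}$. Also $e^\psi=\ell\sinh\int_r^\infty dr/\ell\to1$ at infinity. The Gauss equation reads
\begin{equation}\label{gauss2}
\Delta_\sigma\psi=e^{2\psi}-1+|\alpha|_\sigma^2e^{-2\psi},
\end{equation}
so the derivatives of $\psi$ tend to zero as well.

Surface groups are residually finite. Hence there are closed hyperbolic surfaces $S_n=\{|\zeta|<R\}/\Gamma_n$ with injectivity radii $i_n\to\infty$. Consider the Poincar\'e series $\alpha_n=\sum_{A\in\Gamma_n}A^*\alpha$. A ball of radius $L$ contains at most $Ce^L$ orbit points. So $|\alpha_n-\alpha|_\sigma\le Ce^{-i_n}$ on the Dirichlet domain of $0$. Cutting off $\psi$ at distance $i_n/2$ gives functions $\psi_n$ on $S_n$ that solve \eqref{gauss2} for $\alpha_n$, up to an error tending uniformly to zero.

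By \eqref{super}, $\psi_n+\varepsilon_nh$ is a supersolution and $\psi_n-\varepsilon_nh$ is a subsolution, for suitable $\varepsilon_n\to0$. So there is an exact solution between them. It defines an equivariant minimal immersion $\tilde S_n\to\Hy^3$. For large $n$ it has $\max\kappa>\lambda_*-\varepsilon$, and by \eqref{super} the first Jacobi eigenvalue of $S_n$ is positive.

For every choice of base points, a subsequence of these immersions converges, up to isometries, to $E_\lambda$ or to a plane. By Lemma~\ref{emb}, there are constants such that, for each $L$ and all large $n$, geodesic segments of $\tilde S_n$ of length at most $L$ map to quasi-geodesics with those constants. In $\Hy^3$, a path that is quasi-geodesic on a sufficiently large scale is globally quasi-geodesic, with controlled constants \cite[Ch.~3]{CDP}. Hence the immersions are uniformly quasi-isometric embeddings for large $n$. They are also injective, since double points would be at intrinsic distance bounded above and below, and would survive in a limit. Thus, for large $n$, the holonomy is faithful and convex cocompact, and $S_n$ is embedded in a quasi-Fuchsian manifold.

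Brooks \cite{Brooks} proved that a convex cocompact Kleinian group has arbitrarily small quasiconformal deformations contained in cocompact Kleinian groups. The Jacobi operator of $S_n$ is invertible. By the implicit function theorem, the surface persists under a small deformation of the holonomy. It remains embedded and stable, with $\max\kappa>\lambda_*-\varepsilon$. After passing to finite covers, we may assume that the cocompact group is torsion free.

Finitely generated subgroups of such a group are separable \cite{Agol}. By Scott's criterion \cite{Scott}, every compact subset of the quasi-Fuchsian cover then embeds in a finite cover of the closed manifold. Applying this to our surface finishes the proof.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cmc}]
Let $A^\circ$ be the traceless second fundamental form, with eigenvalues $\pm\kappa$, and put $c=\sqrt{1-H^2}$. Then $\mathcal K=-c^2-\kappa^2$, and the Jacobi operator is $\Delta+2\kappa^2-2c^2$. So $(c^2g,cA^\circ)$ are the fundamental forms of a complete stable minimal immersion of the universal cover into $\Hy^3$ (Lawson's correspondence). Its principal curvatures are $\pm\kappa/c$, and Theorem~\ref{main} applies. Reversing the correspondence for $E_{\lambda_*}$ gives equality.
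\end{proof}

\end{document}
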